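\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\W}{\mathcal W}

\title{Hamilton cycles from few random permutations:\\ Cayley graphs, Latin squares and edge-colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many random generators make a Cayley graph of order $n$ Hamiltonian? How few colours can be guaranteed on a Hamilton cycle of an optimally edge-coloured $K_n$? For both questions the group $\mathbb Z_2^a$ gives the lower bound $\log_2 n$, while a series of works led to the upper bound $C\log n$ for a large constant $C$. We show that the lower bound is the truth. More generally, we prove that the union of $\log_2 n+\omega(1)$ independent random permutations of an $n$-set is Hamiltonian with high probability, assuming only that each permutation sends each point to a uniformly distributed point. Hence $\log_2 n+\omega(1)$ random generators suffice in every group, and indeed in every Latin square, which is best possible. It also follows that every optimally edge-coloured $K_n$ has a Hamilton cycle with $\log_2 n+O(1)$ colours, which is tight up to the additive constant for infinitely many $n$.
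\end{abstract}

\section{Introduction}

A graph is \emph{Hamiltonian} if it has a cycle that visits every vertex. In the classical models of random graphs, such a cycle appears once the obvious obstacles are gone. P\'osa~\cite{Posa} showed that logarithmic average degree is enough in $G(n,p)$, and Robinson and Wormald~\cite{RW} showed that degree three is enough in random regular graphs.

For models with much less randomness, such as random Cayley graphs, the known proofs go through eigenvalues. An \emph{$(n,d,\lambda)$-graph} is an $n$-vertex $d$-regular graph whose non-trivial eigenvalues lie in $[-\lambda,\lambda]$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that these graphs are Hamiltonian when $d/\lambda$ exceeds a large constant, as conjectured by Krivelevich and Sudakov~\cite{KS}. Brada\v c and Janzer~\cite{BJ} allowed $\lambda=(1-\delta)d$ when the degree is at least a large power of $\delta^{-1}\log n$, and M\"uyesser~\cite{Muy} lowered this requirement to $d\ge C\delta^{-6}\log^3n$.

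We study a model in which the degree is logarithmic and $\lambda/d$ may tend to one, so that none of these results applies.

\begin{definition}
A random permutation $\pi$ of an $n$-set $V$ is \emph{$1$-uniform} if $\PP(\pi(x)=y)=1/n$ for all $x,y\in V$. The graph \emph{generated} by permutations $\pi_1,\dots,\pi_k$ has vertex set $V$, and $x$ is adjacent to $\pi_t(x)$ whenever these vertices are distinct.
\end{definition}

Nothing is assumed about the joint distribution of $\pi(x)$ and $\pi(x')$. In our applications, one value of $\pi$ determines all the others. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that the following holds for all $n\ge3$ and $k\ge\log_2n+C$. The graph generated by $k$ independent $1$-uniform permutations of an $n$-set is Hamiltonian with probability at least $1-\eps$.
\end{theorem}

The bound on $k$ cannot be improved, even if we only ask for connectivity. Indeed, let $n=2^a$ and take $a+c$ random translations of $\mathbb Z_2^a$, where $c\ge0$. The graph is connected with probability $\prod_{i=c+1}^{a+c}(1-2^{-i})\le1-2^{-c-1}$. This example also shows how weak the expansion can be. Any $a-1$ vectors lie in a hyperplane, so there is a bisection across which every vertex has at most $c+1$ neighbours.

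\subsection{Random Cayley graphs and Latin square graphs}

A conjecture usually attributed to Lov\'asz says that every connected Cayley graph on at least three vertices is Hamiltonian. It is known for degree at least $n^{1-c}$ when $n$ is large~\cite{BDMP}, and cycles of linear length were recently found in general~\cite{MZ}. Pak and Radoi\v ci\'c~\cite{PR} proposed the weaker conjecture that, for some constant $c\ge1$, a Cayley graph with $c\log_2n$ random generators is Hamiltonian with high probability. Krivelevich and Sudakov~\cite{KS} had shown that $O(\log^5n)$ generators suffice. Christofides and Markstr\"om~\cite{CM} reduced this to $O(\log^3n)$, and Glock, Munh\'a Correia and Sudakov~\cite{GMS} to $O(\log^{5/3}n)$. The conjecture was then proved in~\cite{DMMPS} with a large value of $c$.

This left the optimal value of $c$ open. Christofides and Markstr\"om~\cite{CM} pointed out that $c=1+o(1)$ would follow from the Lov\'asz conjecture. They also introduced a more general model. Given a Latin square $L$ of order $n$ and a set $S$ of its symbols, the graph $G(L,S)$ on $[n]$ joins $i$ to $j$ when $L_{ij}\in S$ or $L_{ji}\in S$. This includes Cayley graphs and Cayley sum graphs, but in general $G(L,S)$ has no symmetry. They proved that $(1+\eps)\log_2n$ random symbols give a connected graph with high probability.

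The cells containing a given symbol form a permutation, which is $1$-uniform when the symbol is chosen uniformly. Thus Theorem~\ref{thm:main} gives the following.

\begin{theorem}\label{thm:latin}
Let $L$ be a Latin square of order $n$, and let $S$ consist of $k$ independent uniformly random symbols. If $k-\log_2n\to\infty$, then $G(L,S)$ is Hamiltonian with high probability. In particular, this holds for the Cayley graph of any group of order $n$ with $k$ random generators.
\end{theorem}

By the example above, the condition $k-\log_2n\to\infty$ is necessary for the groups $\mathbb Z_2^a$.

\subsection{Hamilton cycles with few colours}

A proper edge-colouring of $K_n$ is \emph{optimal} if it uses $n-1$ colours for even $n$, and $n$ colours for odd $n$. Let $f(n)$ be the least integer such that every optimal colouring has a Hamilton cycle with at most $f(n)$ colours. Akbari, Etesami, Mahini and Mahmoody~\cite{AEMM} raised the problem of estimating $f(n)$ in 2007. They proved that $f(n)=O(\sqrt n)$ and conjectured a logarithmic bound. The bounds $O(\log^3n)$, $O(\log^{5/3}n)$ and $O(\log n)$ were obtained in~\cite{BPS}, \cite{GMS} and~\cite{DMMPS}, respectively. We remove the remaining multiplicative constant.

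\begin{theorem}\label{thm:colours}
We have $f(n)\le\log_2n+O(1)$.
\end{theorem}

To deduce this from Theorem~\ref{thm:main}, view each colour class as an involution, and add the identity if $n$ is even. For all $x,y$, exactly one of these $n$ permutations maps $x$ to $y$, so a uniformly chosen one is $1$-uniform.

Colouring each pair $xy$ in $\mathbb Z_2^a$ by $x+y$ gives the known bound $f(2^a)\ge a$, as the colours of a Hamilton cycle must span the space. After deleting a vertex they must also be linearly dependent, since the cycle is odd. Hence $f(2^a-1)\ge a+1$, and the additive term in Theorem~\ref{thm:colours} cannot be dropped. We do not know whether it can be dropped for even $n$.

\subsection{Proof overview and organization}

We call the indices $1,\dots,k$ \emph{colours}. Our strategy has three steps.
\begin{itemize}
\item[\textbf{S1}] Find many small gadgets, called switches, each of which can merge two cycles passing through it.
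\item[\textbf{S2}] Cover almost all other vertices by short paths, called wires, that run between switches.
\item[\textbf{S3}] Use alternating paths through the wires to remove all loose ends and to make the structure connected.
\end{itemize}
Rotating a linear forest until its ends lie on a linking structure is the method of~\cite{DMMPS}. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL} carried it out in a graph that expands only locally, taking the other connections from a second graph. Our early and late colours share the work in a similar way. The switches are versions of the comparators of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} and M\"uyesser~\cite{Muy}, and they merge cycles as in the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}.

The difficulty is that only $O(1)$ colours may be wasted. An alternating path in \textbf{S3} goes through the colours in order and uses or skips each one. Every colour can at most double the number of vertices that such paths reach, so nearly all colours must do so, including those spent on \textbf{S1} and \textbf{S2}. We therefore build the wires in rounds that change geometrically fewer edges, so that most alternating paths survive the later rounds. We also show that when such a path returns to a wire, it almost always performs a P\'osa rotation, which does no harm.

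Section~\ref{sec:tools} collects our tools. Steps \textbf{S1} and \textbf{S2} are carried out in Sections~\ref{sec:chains} and~\ref{sec:forest}. Section~\ref{sec:reduction} reduces the theorem to finding disjoint alternating paths, and Section~\ref{sec:link} finds them.

\section{Tools and preliminaries}\label{sec:tools}

Throughout, $V$ is an $n$-set, $n$ is large, and
\[\ell=\lceil\log_2n\rceil,\qquad m=\lfloor\ell^{1/20}\rfloor.\]
The exponent in $\ell^{O(1)}$ is always an absolute constant, and $\ell^{O(1)}=2^{o(m)}$. We abbreviate `with probability $1-o(1)$' to whp. We write $N_H(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and $J$ for the all-ones matrix. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the Frobenius norm for matrices. Note that $1$-uniformity is preserved by taking inverses and by composing with fixed permutations.

\subsection{Random subproducts}

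Given permutations $\tau_1,\dots,\tau_b$ and $S=\{t_1<\dots<t_j\}\subset[b]$, let $\tau_S=\tau_{t_j}\circ\dots\circ\tau_{t_1}$. The \emph{kernel} of the sequence is the doubly stochastic matrix
\[P(x,y)=2^{-b}\,|\{S\subset[b]:\tau_S(x)=y\}|.\]
The first lemma is a computation of Erd\H os and R\'enyi~\cite{ER}, who stated it for groups.

\begin{lemma}\label{lem:ER}
If each $\tau_t$ is $1$-uniform conditionally on the earlier ones, then $\EE\|P-J/n\|^2=(n-1)2^{-b}$.
\end{lemma}
\begin{proof}
For $b=0$ the value is $n-1$. Appending $\tau$ replaces each row $f$ of $P-J/n$ by $(f+f\circ\tau^{-1})/2$. As $f$ has sum zero, $\EE\langle f,f\circ\tau^{-1}\rangle=0$, so the expected squared norm is halved.
\end{proof}

The next lemma controls all rows at once.

\begin{lemma}\label{lem:sup}
Fix $0<\theta<1$, and let $f:V\to[0,1]$ have average at most $2^{-51}\theta$. If $P$ is the kernel of $b\ge\ell/20$ independent $1$-uniform permutations, then whp $\sum_yP(x,y)f(y)\le\theta$ for all $x\in V$.
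\end{lemma}
\begin{proof}
Let $f_b=f$ and $f_{t-1}=(f_t+f_t\circ\tau_t)/2$, so that $f_0=Pf$. Let $\phi(u)=\max\{u-\theta/2,0\}^{50}$ and $\Phi_t=\sum_x\phi(f_t(x))$. We have
\[\phi\Big(\frac{u+v}2\Big)\le\big(2^{-50}+\mathbf 1_{v>\theta/2}\big)\phi(u)+\big(2^{-50}+\mathbf 1_{u>\theta/2}\big)\phi(v).\]
This follows from convexity if $u,v>\theta/2$, and from the definition of $\phi$ otherwise. Each $f_t$ has the same average as $f$, so it exceeds $\theta/2$ at no more than $2^{-50}n$ points. Since $\tau_t$ is independent of $f_t$, we get $\EE\Phi_{t-1}\le2^{-48}\EE\Phi_t$. Thus $\EE\Phi_0\le n2^{-48b}=o(1)$, and whp $\Phi_0<\phi(\theta)$.
\end{proof}

\subsection{Matchings}

\begin{lemma}\label{lem:match}
Let each of $\mathcal A,\mathcal B$ be a family of disjoint $L$-subsets of $V$, with $|\mathcal B|-|\mathcal A|=e\ge0$. Let $\pi_1,\dots,\pi_b$ be independent and $1$-uniform. Join $A\in\mathcal A$ to $B\in\mathcal B$ if some $\pi_t(A)$ meets $B$. Then the expected number of members of $\mathcal A$ missed by a maximum matching is at most
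\[\min\{\,|\mathcal A|\exp(-beL/n),\ n/(bL)\,\}.\]
\end{lemma}
\begin{proof}
We expose the permutations one at a time. Suppose $u$ members of $\mathcal A$ are unmatched. The next permutation defines a bipartite multigraph on the unmatched sets, with maximum degree at most $L$ and $u(u+e)L^2/n$ edges in expectation. By K\H onig's edge-colouring theorem, we can decrease $u$ by at least $u(u+e)L/n$ in expectation. This gives the first bound. For the second, let $y_t$ be the expectation of $uL/n$ after $t$ steps. By Jensen's inequality $y_{t+1}\le y_t-y_t^2$, and so $y_b\le1/b$.
\end{proof}

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
Let $(\mathcal F_i)_{i\in I}$ be finitely many finite families of sets of size at most $s$. Suppose that for every nonempty $I'\subset I$ and every set $D$ with $|D|\le2s|I'|$, some member of $\bigcup_{i\in I'}\mathcal F_i$ is disjoint from $D$. Then there are pairwise disjoint sets $F_i\in\mathcal F_i$, $i\in I$.
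\end{theorem}

\subsection{Switches}

A \emph{switch} is a graph with four distinct \emph{terminals} $a_1,a_2,b_1,b_2$ whose vertices can be partitioned into an $a_1,b_1$-path and an $a_2,b_2$-path, and also into an $a_1,b_2$-path and an $a_2,b_1$-path. These partitions are its two \emph{states}.

As in~\cite{Muy}, any even cycle can be turned into a switch. Let its vertices be $v_i$, $i\in\mathbb Z_{2c}$, and add disjoint paths from $v_i$ to $v_{-i}$, for $2\le i\le c-1$, with new internal vertices. Take $(a_1,a_2,b_1,b_2)=(v_0,v_c,v_1,v_{-1})$. Each perfect matching of the cycle, together with the added paths, gives one of the states.

\begin{lemma}\label{lem:merge}
Let $G$ contain a nonempty family of vertex-disjoint switches. Let $H$ be a multigraph on $V(G)$ formed by edges of $G$, in which terminals have degree $1$, other vertices of switches have degree $0$, and all remaining vertices have degree $2$. If the union of $H$ and the switches is connected, then $G$ is Hamiltonian.
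\end{lemma}
\begin{proof}
Adding a state of each switch to $H$ gives a spanning $2$-regular multigraph. Choose the states so that it has as few cycles as possible. If the two paths of a switch were on different cycles, then changing its state would merge these cycles. So each switch lies on one cycle, and by connectivity there is only one cycle.
\end{proof}

\section{Chains of switches}\label{sec:chains}

A \emph{chain} consists of $2^m$ disjoint switches in a row, together with disjoint paths that join a terminal of each switch to a terminal of the next and otherwise avoid the switches. The remaining $2^{m+1}+2$ terminals are the \emph{ports} of the chain. In this section we find many chains using a small share of the colours.

\begin{lemma}\label{lem:chains}
Let $G'$ be generated by $d=\lfloor\ell/20\rfloor$ independent $1$-uniform permutations. Then whp $G'$ contains $\lfloor n/(2^m\ell^7)\rfloor$ disjoint chains, each with at most $2^m\ell^4$ vertices.
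\end{lemma}

The graph $G'$ may be disconnected, so we work inside a weakly expanding subgraph. We first show that $G'$ has no small dense subgraphs.

\begin{lemma}\label{lem:sparse}
Let $j=\lfloor\sqrt\ell\rfloor$. Whp $G'$ has average degree at least $d-1$, and has no subgraph on at most $2^j$ vertices with minimum degree at least $d/100$.
\end{lemma}
\begin{proof}
The expected number of pairs $(x,t)$ with $\pi_t(x)\in\{x,\pi_1(x),\dots,\pi_{t-1}(x)\}$ is at most $d^2$. This gives the first assertion.

Suppose $H$ is a subgraph as in the statement, and let $x\in V(H)$. At least $(d/100-2j)^j$ words $\pi_{t_j}^{\pm1}\cdots\pi_{t_1}^{\pm1}$ with distinct indices map $x$ into $V(H)$. By averaging, we can order the indices and give each one a sign so that at least $(d/100-2j)^j/(2^jj!)>2^{j+1}$ of these words respect the order and the signs. Three of them agree at $x$.

There are at most $n(2d)^{3j}=n^{1+o(1)}$ choices for $x$ and such a triple of words. It thus suffices to show that a given triple agrees at $x$ with probability $n^{-2}$. After relabelling and inverting, the words are $\pi_{S_1},\pi_{S_2},\pi_{S_3}$ for distinct sets $S_i$. Let $t$ be the largest index in some but not all of these sets. We may assume that $t\notin S_1\triangle S_2$. After cancelling common final factors, the event $\pi_{S_1}(x)=\pi_{S_2}(x)$ depends only on indices below $t$. It has probability $1/n$, as we see by exposing the largest index of $S_1\triangle S_2$ last. Given all permutations with index below $t$, the event $\pi_{S_1}(x)=\pi_{S_3}(x)$ also has probability $1/n$.
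\end{proof}

Next we need a simple form of the expanders of Koml\'os and Szemer\'edi~\cite{KSz}.

\begin{lemma}\label{lem:exp}
A graph with at most $n$ vertices and average degree $d'>0$ has a subgraph $H$ with $\delta(H)\ge d'/4$ such that $|N_H(X)|\ge|X|/(4\ell)$ whenever $|X|\le|H|/2$.
\end{lemma}
\begin{proof}
Choose $H$ to maximize $e(H)/|H|^{1+1/\ell}$. Then $\delta(H)\ge e(H)/|H|\ge d'/4$, as $n^{1/\ell}\le2$. Let $x=|X|\le|H|/2$ and $y=|N_H(X)|$, where we may assume $y\le x/2$. Every edge lies inside $X\cup N_H(X)$ or avoids $X$, so maximality gives $|H|\le(x+y)(3/4)^{1/\ell}+|H|-x$. Hence $y\ge x/(4\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chains}]
Assume the conclusion of Lemma~\ref{lem:sparse}. Then any $s\le2^j$ vertices span at most $ds/100$ edges. We find the chains greedily. The earlier chains cover at most $n/\ell^3$ vertices and $\Delta(G')\le2d$, so the rest of $G'$ has average degree at least $0.9d$. Take $H$ in it by Lemma~\ref{lem:exp}. Then $\delta(H)\ge d/5$, and so $|H|>2^j$.

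\paragraph{Even cycles.}
We choose $2^m$ even cycles in $H$, of length at most $d/10$ and at pairwise distance at least three. At each step only $o(|H|)$ vertices are within distance two of the earlier cycles. The other vertices span a bipartite subgraph of minimum degree $\Omega(d)$, which has a cycle of length $O(\ell/\log\ell)$ by the Moore bound. Let $U$ be the set of vertices on the chosen cycles. Every vertex of $H$ has neighbours on at most one cycle, and thus has at least $d/10$ neighbours outside $U$.

\paragraph{Private trees.}
Let $B$ be the set of vertices within distance $8m$ of $U$ in $H$, so $|B|=2^{O(m\log\ell)}\le2^j/3$. For nonempty $X\subset B$, at least $2|X|$ vertices outside $U$ have a neighbour in $X$. Indeed, otherwise fewer than $3|X|$ vertices would span at least $d|X|/20$ edges. By Hall's theorem, we can give each vertex of $B$ two of its neighbours outside $U$ as children, so that no vertex has two parents. Since vertices of $U$ have no parent, we obtain disjoint complete binary trees $T_u$ of depth $8m$, rooted at the vertices $u\in U$. The \emph{top} of $T_u$ consists of its vertices of depth at most $2m$.

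\paragraph{Connecting.}
To complete a chain, we must join certain disjoint pairs in $U$ by disjoint paths with no internal vertex in $U$. We join each pair $u,v$ in turn by a path on at most $\ell^3$ vertices that avoids the earlier paths and the tops of all trees other than $T_u,T_v$. At most $2^{4m}$ vertices are forbidden.

The earlier paths avoid the top of $T_u$ and have fewer than $2^{2m}$ vertices in total. So they miss a whole subtree of $T_u$ rooted at depth $2m$. After deleting the forbidden vertices, the ball of radius $8m$ about $u$ therefore has at least $2^{6m}$ vertices. It then grows by a factor of at least $1+1/(8\ell)$ per step, until it has more than $|H|/2$ vertices. The same holds for $v$, which gives a $u,v$-path of length $O(\ell^2)$. The resulting chain has at most $2^m\ell^4$ vertices.
\end{proof}

\section{Building the linear forest}\label{sec:forest}

From now on, we fix integers $g_0$ and $C$, where $g_0$ is large in terms of $\eps$, $C$ is large in terms of $g_0$, and $n$ is large in terms of $C$. Let $k=\ell+C\le2\ell$, and let $G$ be generated by independent $1$-uniform permutations $\pi_1,\dots,\pi_k$, which we expose in order.

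In this section we cover almost all vertices by short paths between ports. For bookkeeping, we direct the paths of every linear forest. An isolated vertex is both the first and the last vertex of its path.

\subsection{One round}

\begin{lemma}\label{lem:round}
Let $100\le g\le\ell$, and let $F$ be a linear forest on a subset of $V$ whose paths have at most $\sqrt n$ vertices. Let $X$ be a set of last vertices and $Y$ a set of first vertices such that no path meets both, and $|X|=|Y|=q\ge2^{-g}n$. Suppose that $q\ge n/5$ or $e(F)\ge n/2$. Consider $g^{10}$ consecutive unexposed colours. Before exposing them, we can choose
\begin{itemize}
\item an integer $0\le h\le\log_2(n/q)$ and disjoint families $L_0,\dots,L_{2h+1}$ of paths of $F$, and
\item disjoint intervals $I_1,\dots,I_{2h+1}$ of these colours, called blocks, each directly preceded by $g$ of these colours that lie in no block,
\end{itemize}
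such that, with probability at least $1-g^{-2}$, there is a linear forest $F'$ on $V(F)$ with the following properties.
\begin{itemize}
\item[\textbf{\upshape A1}] $F'$ arises from $F$ by deleting at most $2gq$ edges and adding edges of the form $(u,\pi_t(u))$, where, for some $j$, we have $t\in I_j$, $u$ lies in $L_{j-1}$ and $\pi_t(u)$ lies in $L_j$.
\item[\textbf{\upshape A2}] Exactly $q-\lfloor6q/g\rfloor$ vertices of $X$ gain an out-edge, equally many vertices of $Y$ gain an in-edge, and all other in- and out-degrees are unchanged.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h\ge0$ be least with $2^hq\ge n/g^4$, and note that $h\le g$. Give each block $g^8$ colours. If $h\ge1$, then $e(F)\ge n/2$ and $2^hq<2n/g^4$. In this case, split the paths into $g^2$ families with at least $n/(3g^2)$ edges each. Let $L_1,\dots,L_{2h}$ be the families with the fewest vertices of $X\cup Y$. They contain at most $4q/g$ such vertices, which we discard. In all cases, let $L_0$ and $L_{2h+1}$ consist of the paths of the remaining vertices of $X$ and $Y$, respectively.

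We grow disjoint binary trees of depth $h$ from the remaining vertices of $X$. For $j=1,\dots,h$, we use the two halves of $I_j$ to match each node $u$ of depth $j-1$ to two private heads $\pi_t(u)$ of edges in $L_j$. The tails of these edges are the children of $u$. Each time, Lemma~\ref{lem:match} applies with $L=1$ and $e\ge n/(4g^2)$, so the expected proportion of unmatched nodes is at most $\exp(-g^2)$. Symmetrically, we grow trees from $Y$ through $L_{2h},\dots,L_{h+1}$, using the inverses of the colours in $I_{2h+1},\dots,I_{h+2}$ and exchanging heads with tails. The expected number of incomplete trees is at most $2^{h+2}q\exp(-g^2)\le q/g^4$. So, with probability at least $1-g^{-3}$, we can keep the same number, at least $q-5q/g$, of complete trees on each side.

Now apply Lemma~\ref{lem:match} to their leaf sets, with $L=2^h$ and the colours in $I_{h+1}$. The expected number of unmatched trees on each side is at most $n/(g^82^h)\le q/g^4$. With probability at least $1-g^{-3}$, we can thus select $q-\lfloor6q/g\rfloor$ matched pairs of trees. Each pair gives a walk from $X$ to $Y$ that alternates between new edges and edges of $F$, and no edge of $F$ is used twice. Exchanging edges along these walks gives \textbf{A1} and \textbf{A2}. No cycle appears, as every new edge goes from some $L_{j-1}$ to $L_j$.
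\end{proof}

We call an application of Lemma~\ref{lem:round} a \emph{round of order $g$}. By \textbf{A1}, each path of $F'$ consists of at most $2h+2$ subpaths of $F$, joined by edges from distinct blocks. In a \emph{halving round}, $F$ has $f$ paths and we take $X,Y$ on two disjoint sets of $q=\lfloor f/2\rfloor$ paths. Afterwards there are between $f/2$ and $0.55f$ paths.

\subsection{The three stages}

\paragraph{Stage 1.}
Start with the edgeless forest on $V$. For $i=1,2,\dots$, perform a halving round of order $g_0+i$, until at most $n/\ell^3$ paths remain. Before round $i$ there are between $2^{1-i}n$ and $0.55^{i-1}n$ paths, so the conditions on $q$ in Lemma~\ref{lem:round} hold.

\paragraph{Stage 2.}
Apply Lemma~\ref{lem:chains} to the next $\lfloor\ell/20\rfloor$ colours. Call a vertex \emph{ordinary} if it lies in no chain. The number $p$ of ports is even, and $n/\ell^7\le p\le n/\ell^3$. Delete the vertices of the chains from the forest, which leaves at most $2n/\ell^3$ paths. Perform halving rounds of order $m$ until at most $p/4$ paths remain. Then delete edges to obtain exactly $p/2$ paths, each with at most $\lceil4n/p\rceil$ vertices. Finally, add the ports as isolated vertices.

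\paragraph{Stage 3.}
The forest now has $q$ ordinary last vertices, $q$ ordinary first vertices and $2q$ isolated ports, where $q=p/2$. Perform a round of order $m$ in which $X$ is the set of ordinary last vertices and $Y$ consists of $q$ isolated ports. Then perform one in which $X$ consists of $q$ isolated ports and $Y$ is the set of ordinary first vertices. By \textbf{A2}, we are in the same situation with $\lfloor6q/m\rfloor$ in place of $q$. Repeat this pair of rounds until $q<2^{-m}n$.

\medskip
Let $F^*$ be the final forest. For a colour $t$, let $F_t$ be the forest at the start of the round containing $t$. If $t$ is in no round, let $F_t$ be the forest at the moment $t$ is exposed.

Ports always have degree at most one in the forest. A path is \emph{closed} if its ends are two distinct ports. The \emph{deficiency} of a vertex $v$ is $1-d_{F^*}(v)$ if $v$ is a port, and $2-d_{F^*}(v)$ if $v$ is ordinary.

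\begin{lemma}\label{lem:forest}
With probability at least $1-1/g_0-o(1)$, the three stages succeed using at most $\ell/19$ colours, and the following hold.
\begin{itemize}
\item[\textbf{\upshape B1}] There are at most $3m$ rounds, each of order at most $m$. At all times, every path has at most $M=(2m+2)^{3m}$ vertices.
\item[\textbf{\upshape B2}] The total deficiency is even and at most $4\cdot2^{-m}n$.
\item[\textbf{\upshape B3}] The closed paths of $F^*$ with at most $\ell^8$ vertices contain $n-O(n/\ell^3)$ edges.
\item[\textbf{\upshape B4}] If $t$ is in round $i>g_0$ of Stage~1, then $F_t$ and $F^*$ share at least $n-0.6^in-O(mn/\ell^3)$ edges. For all colours $t$ after Stage~1, they share $n-O(mn/\ell^3)$ edges.
\end{itemize}
\end{lemma}
\begin{proof}
Stages 1 and 2 have $O(\log\ell)$ rounds, and Stage~3 has at most $2m$. This gives \textbf{B1}, for as long as the construction runs. Since $M\le\sqrt n$, Lemma~\ref{lem:round} always applies. The rounds use at most $3m^{11}=o(\ell)$ colours. The failure probability is at most $\sum_{i\ge1}(g_0+i)^{-2}+3/m+o(1)$. The total deficiency is $4q$ for the final value of $q$, which gives \textbf{B2}.

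During the first $100$ pairs of rounds of Stage~3, we have $q\ge n/\ell^{13}$, and so $h=O(\log\ell)$. After them, every path has at most $(\log\ell)^{O(1)}n/p\le\ell n/p\le\ell^8$ vertices, while $q=O(p/\ell^5)$. At that moment, at most $4q$ paths are not closed. The later rounds delete $O(mq)$ edges in total, and a closed path that loses no edge is a path of $F^*$. So the paths that are not closed, or do not survive, have $O(mq\ell n/p)=O(n/\ell^3)$ vertices in total. As the forest has $n-O(n/\ell^3)$ edges, \textbf{B3} follows.

Finally, if $t$ is in round $i>g_0$ of Stage~1, then $e(F_t)\ge n-0.55^{i-1}n$, and each round $i'\ge i$ of that stage deletes at most $2i'\,0.55^{i'-1}n$ edges. These losses sum to at most $0.6^in$, as $g_0$ is large. After Stage~1, the forest always has $n-O(n/\ell^3)$ edges, and $O(mn/\ell^3)$ edges are deleted in total. This proves \textbf{B4}.
\end{proof}

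\section{Reduction to a linking problem}\label{sec:reduction}

To apply Lemma~\ref{lem:merge}, we must remove the remaining deficiency and make the structure connected. In this section we express both goals as tasks of finding alternating paths, and we give each task many possible starting points. Set
\[r=\lfloor\sqrt m\rfloor,\qquad j_0=\lceil\log\log\ell\rceil,\qquad R=r^{j_0}.\]
Then $R$ exceeds every fixed power of $\ell$, and $R=2^{o(m)}$.

\paragraph{Clusters.}
Regard the closed paths of $F^*$ as the edges of a multigraph whose vertices are the chains, and choose a spanning tree in each component. The union of the chains and closed paths of one such tree is a \emph{cluster}. The other closed paths are \emph{spare}. Each spare path has both ends in one cluster.

A cluster is \emph{rich} if it has at least $2R$ spare paths. If a cluster has $c$ chains and all its ports lie on closed paths, then it has at least $c2^m\ge2R$ spare paths. Hence every cluster that is not rich has a port whose path in $F^*$ contains a deficient vertex.

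For each rich cluster, set aside $2R$ spare paths and \emph{mark} one edge on each. Let $\W_0$ be the set of remaining spare paths of rich clusters that have at most $\ell^8$ vertices. There are at most $2^{-m}n$ clusters, so by \textbf{B3} these paths contain $n-O(n/\ell^3)$ edges.

\paragraph{Spreading the deficient vertices.}
Let $X_0$ be the multiset in which each vertex appears as often as its deficiency. For $j=1,\dots,j_0$, we choose $r$ private edges of paths in $\W_{j-1}$ for each member $y$ of $X_{j-1}$, such that their heads are adjacent to $y$ in $G$. Their tails are the \emph{children} of $y$. Let $X_j$ be the set of all these children, and obtain $\W_j$ from $\W_{j-1}$ by removing the paths that meet $X_j$. By \textbf{B2} we have $|X_j|\le4R2^{-m}n\le2^{-2m/3}n$, and so each $\W_j$ still contains $n-O(n/\ell^3)$ edges.

We check that step $j$ can be done with $b=\lfloor\ell/j_0^2\rfloor$ new colours. Let $A$ be the set of heads of edges in $\W_{j-1}$, so $|V\setminus A|\le n/\ell^2$. For a given $y$, the probability that $\pi_t(y)\notin A$ for at least $b/2$ of these colours is at most $2^b\ell^{-b}\le n^{-2}$. For a given $z$, the probability that $\pi_t^{-1}(z)\in X_{j-1}$ for at least $s=\lceil4\ell/m\rceil$ of them is at most $(b2^{-2m/3})^s\le n^{-2}$. Suppose that none of these events occurs. Since $b/2\ge2rs$ and multiplicities in $X_{j-1}$ are at most two, Hall's theorem gives the required edges.

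Thus whp all $j_0$ steps succeed, and each member of $X_0$ has $R$ descendants in $X_{j_0}$. The paths in $\W_{j_0}$ are called \emph{wires}. We refer to everything done so far as \emph{the construction}. It uses at most $\lfloor\ell/10\rfloor$ colours.

\begin{definition}\label{def:route}
A \emph{route} from $x_0$ is a sequence $x_0,z_1,x_1,\dots,z_j,x_j$ such that the following hold for each $a\in[j]$.
\begin{itemize}
\item $x_{a-1}z_a\in E(G)$, and $z_ax_a$ is an edge of a wire, in either direction.
\item This wire contains none of $x_0,\dots,x_{a-1}$, with one exception. If $a\ge2$, it may contain $x_{a-1}$, provided that $x_a$ lies strictly between $x_{a-1}$ and $z_a$ on it. In that case, step $a$ is a \emph{rotation}.
\end{itemize}
A \emph{link} between $x$ and $x'$ consists of routes from $x$ and $x'$ that use disjoint sets of wires and have adjacent last vertices. We require that each route has at least one step, and that neither has a rotation as its second step.
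\end{definition}

To \emph{flip} a link, we delete its edges $z_ax_a$, and add its edges $x_{a-1}z_a$ and the edge between the two last vertices. This raises the degrees of $x$ and $x'$ by one and changes no other degree.

\paragraph{Tasks.}
A \emph{task} consists of two lists of $R$ \emph{options}. There are two kinds.
\begin{itemize}
\item Split $X_0$ into pairs. Each pair is a task, whose lists are the descendants in $X_{j_0}$ of its two members. Here an option is one vertex.
\item Order the rich clusters, and split the marked edges of each into two lists of size $R$. Each two consecutive clusters form a task, which takes one unused list from each. Here an option is the pair of ends of a marked edge.
\end{itemize}
There are at most $3\cdot2^{-m}n$ tasks. The options are pairwise disjoint and avoid all wires. A \emph{solution} of a task consists of an option from each list, together with one or two links that match the vertices of the first option to those of the second. If there are two links, they must use disjoint sets of wires.

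\begin{lemma}\label{lem:reduce}
If the tasks have solutions that use pairwise disjoint sets of wires, then $G$ is Hamiltonian.
\end{lemma}
\begin{proof}
We modify the union of $F^*$ and the chains, allowing multiple edges. Flip all links, and delete the chosen marked edges. For each $y_0\in X_0$, let $y_0,y_1,\dots,y_{j_0}$ be the line of descent to its chosen option. For each $j\in[j_0]$, delete the edge of $F^*$ with tail $y_j$ and join its head to $y_{j-1}$. No edge is deleted twice, and each degree rises by exactly the deficiency. By Lemma~\ref{lem:merge}, it remains to show that the result is connected. Note that no edge of a cluster was deleted.

Consider a wire used by a route, and recall that both its ends lie in one rich cluster. If it is used only at step $a$, then its two pieces, which contain $z_a$ and $x_a$, are connected through that cluster. Otherwise it is used at two steps $a$ and $a+1$, and it splits into three pieces. The vertex $z_{a+1}$ lies in an outer piece, and the middle piece contains $x_{a+1}$ and one of $z_a,x_a$. If it contains $x_a$, then the new edge $x_az_{a+1}$ and the cluster connect all three pieces. So in either case the middle piece, and hence $x_{a+1}$, is connected to $z_a$.

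It follows that the two ends of each link are connected to each other. They are also connected to a rich cluster, since the first wire of each route is used only once. Thus every piece of a wire is connected to a rich cluster. The ends of a deleted marked edge remain attached to its cluster, so the tasks of the second kind put all rich clusters in one component $K$.

Next, follow a piece of a path in $\W_{j-1}\setminus\W_j$ in the direction of $F^*$. It ends at a port of a rich cluster or at some $y_j$. In the latter case it is joined to a piece of a path in $\W_j\setminus\W_{j+1}$ or, if $j=j_0$, to a link. By downward induction on $j$, all these pieces lie in $K$, and so does $X_0$. Hence $K$ contains all paths that are not closed and all clusters that are not rich. Every other vertex is attached to a cluster, so $K$ is spanning.
\end{proof}

\section{Finding the links}\label{sec:link}

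We now solve the tasks. We first define random walks on the wires that use nearly all colours, and show that they usually are routes. We then concatenate such walks to obtain links, and finish with Haxell's theorem. Set
\[\theta=10^{-3},\qquad\beta=2^{-51}\theta,\qquad T_i=i\lfloor\ell/10\rfloor\quad(1\le i\le4).\]
Let $T_0$ be the last colour of round $g_0$ of Stage~1. It depends only on $g_0$.

\subsection{Passes}

For $T_0<t<k$, define $\nu_t(z)$ as follows. If $t$ lies in the block $I_j$ of a round and $z$ lies in $L_{j-1}$, then $\nu_t(z)$ is the successor of $z$ in $F_t$. In all other cases it is the predecessor of $z$ in $F_t$. This rule is injective where it is defined, and we extend it to a permutation of $V$ that is determined at the same time as $F_t$. If the construction has already failed, let $\nu_t$ be the identity.

Let $\tau_t=\nu_t\circ\pi_t$. This is $1$-uniform conditionally on the earlier colours. Moreover, given the first $T_1$ colours, the permutations $\tau_t$ with $t>T_1$ are independent. Let $P$ be the kernel of $(\tau_t)_{T_0<t<k}$, and let $P'$ be the kernel of $(\tau_t)_{T_0<t\le T_2}$.

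Say that $z$ is \emph{$t$-usable} if $\nu_t(z)$ is given by the rule and $z\nu_t(z)$ is an edge of a wire. By \textbf{B4}, the number of vertices that are not $t$-usable is at most
\begin{equation}\label{eq:usable}
0.6^in+n/\ell^2\ \text{ in round $i$ of Stage 1},\qquad n/\ell^2\ \text{ after Stage 1}.
\end{equation}

For $S=\{t_1<\dots<t_j\}\subset(T_0,k)$, the \emph{pass} from $x$ with colours $S$ is the sequence
\[x_0=x,\qquad z_a=\pi_{t_a}(x_{a-1}),\qquad x_a=\nu_{t_a}(z_a)\qquad(a\in[j]).\]
It ends at $\tau_S(x)$. It is \emph{proper} if it is a route and each $z_a$ is $t_a$-usable. It \emph{meets} a wire $W$ if $x_a\in W$ for some $a\ge1$. In a \emph{random pass}, $S$ is a uniformly random subset of $(T_0,k)$. In a \emph{short random pass}, $S$ is a uniformly random subset of $(T_0,T_2]$. For fixed $S$ and $a$, the maps $x\mapsto x_a$ and $x\mapsto z_a$ are bijections. Hence, for every wire $W$,
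\begin{equation}\label{eq:load}
\sum_{x\in V}\PP(\text{a random pass from $x$ meets }W)\le k\ell^8.
\end{equation}

Let $\Omega$ be the set of $x$ such that a short random pass from $x$ is proper with probability at least $1-\theta$, and $P'(x,y)\le n^{-1/20}$ for all $y$. The next lemma is what lets us reuse the colours that built the wires.

\begin{lemma}\label{lem:omega}
With probability at least $1-\eps/3$, the construction succeeds and $|V\setminus\Omega|\le\beta n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ER}, $\EE\|P'-J/n\|^2=O(n^{4/5})$. So whp only $o(n)$ vertices violate the condition on $P'$.

For the other condition, all counts below are taken to be zero if the construction fails. Call $S\subset(T_0,T_2]$ \emph{padded} if, for every block after $T_0$, it contains one of the $g$ colours directly before the block, where $g$ is the order of the round. A random $S$ fails to be padded with probability at most $\sum_{g>g_0}(2g+1)2^{-g}+o(1)$. By~\eqref{eq:usable}, for each $S$ the proportion of starting vertices for which some $z_a$ is not usable is at most $\sum_{i>g_0}(2i)^{10}0.6^i+o(1)$. Both sums tend to zero as $g_0\to\infty$. By Markov's inequality, it is therefore enough to prove the following claim and sum it over the at most $k^2$ pairs $a<b$.

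\begin{claim}
Fix $S$ and $0\le a<b\le|S|$. Consider the starting vertices for which $S$ is padded, $z_b$ is $t_b$-usable and $x_a$ lies on the wire of $x_b$. In expectation, all but $n^{o(1)}$ of them satisfy $a=b-1\ge1$ and have $x_b$ strictly between $x_a$ and $z_b$.
\end{claim}

Let $\rho=\tau_{t_b}\circ\dots\circ\tau_{t_{a+1}}$. We may count the vertices $y=x_a$ instead of the starting vertices, and then $x_b=\rho(y)$. Let $Q$ be the directed subpath of the wire whose ends are $x_a$ and $x_b$.

Suppose first that $Q$ is a single vertex or is contained in $F_{t_b}$. Given the colours before $t_b$, the vertex $\rho(y)$ is uniform, and by \textbf{B1} it must take one of at most $M$ values. The expected number of such $y$ is at most $M$.

Otherwise there is a round, which contains $t_b$ or comes later, that turns a forest $F\not\supset Q$ into a forest $F'\supset Q$. Condition on the history at the start of this round. This fixes $\nu_t$ for all its colours $t$, while the corresponding $\pi_t$ are independent and $1$-uniform. Let $\sigma$ be a permutation of $V$ that extends the successor map of $F$. By \textbf{A1}, the first vertex of $Q$ is mapped to the last by a word
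\[w=\sigma^{i_c}\pi_{u_c}\sigma^{i_{c-1}}\cdots\pi_{u_1}\sigma^{i_0},\]
where $1\le c\le2m+1$, the exponents lie in $[0,M)$, and $u_1,\dots,u_c$ lie in distinct blocks of the round. So $y$ is a fixed point of $w^{-1}\rho$ or of $w\rho$.

If some colour of the round occurs exactly once in such a product, then the product is $1$-uniform, and it has one fixed point in expectation. There are at most $3m$ rounds and $(kM)^{O(m)}=n^{o(1)}$ words for each. These cases thus contribute $n^{o(1)}$ in total.

In the remaining case, $u_1,\dots,u_c$ are exactly those colours among $t_{a+1},\dots,t_b$ that belong to the round. In particular, $t_b$ lies in a block $I_j$ of the round. As $S$ is padded, we have $b\ge2$, and $t_{b-1}$ lies in $I_j$ or among the $g$ colours before it. So $t_{b-1}$ belongs to the round but is not one of the $u_i$. This forces $a=b-1$ and $c=1$. Thus $Q$ follows a path of $L_{j-1}$, takes one new edge, and follows a path of $L_j$.

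If $x_b$ is the last vertex of $Q$, then it lies in $L_j$, and the definition of $\nu_{t_b}$ makes $z_b$ its successor in $F$. If $x_b$ is the first vertex of $Q$, then it lies in $L_{j-1}$, and $z_b$ is its predecessor in $F$. Either way, $z_b$ is not the neighbour of $x_b$ on $Q$. Since $z_bx_b$ is an edge of the wire, $x_b$ lies strictly between $x_a$ and $z_b$. This proves the claim and the lemma.
\end{proof}

The \emph{zone} $Z(x)$ consists of the wire containing $x$, if there is one, and all wires that a short random pass from $x$ meets with probability at least $\ell^{-4}$. The set $\Omega$ and the zones are determined by the first $T_2$ colours. Each zone has at most $1+k\ell^4$ wires, and by~\eqref{eq:load} each wire lies in $\ell^{O(1)}$ zones.

Let $x\in\Omega$. At any time from $T_2$ on, a random pass from $x$ is at any given vertex with probability at most $n^{-1/20}$. Therefore
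\begin{equation}\label{eq:light}
P(x,y)\le n^{-1/20}\ \text{ for all }y,\qquad
\PP(\text{a random pass from $x$ meets }W)\le2\ell^{-4}\ \text{ for }W\notin Z(x).
\end{equation}

A pass is \emph{good} if it is proper, it uses a colour after $T_2$, its end $x_j$ lies in $\Omega$, and no wire in $Z(x_j)$ contains any of $x_0,\dots,x_{j-1}$. For $w,w'\in V$, take independent random passes from $w$ and $w'$. Let $\kappa(w,w')$ be $n$ times the probability that they meet a common wire and $\pi_k$ maps the end of the first to the end of the second.

\begin{lemma}\label{lem:late}
With probability at least $1-\eps$, the construction succeeds and the following hold.
\begin{itemize}
\item[\textbf{\upshape C1}] $\|P-J/n\|\le\theta^2$.
\item[\textbf{\upshape C2}] For all but $\ell^{O(1)}$ vertices $x\in\Omega$, a random pass from $x$ is good with probability at least $1-5\theta$.
\item[\textbf{\upshape C3}] Each vertex $x$ of an option can be given an \emph{entry} $x^*=\tau_t(x)\in\Omega$, for some $t$ such that $\pi_t(x)$ is $t$-usable, so that the two entries of each marked edge have disjoint zones.
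\item[\textbf{\upshape C4}] Only $o(n^2)$ pairs $(w,w')$ have $\kappa(w,w')>\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ER}, \textbf{C1} fails with probability at most $2^{T_0+1-C}\theta^{-4}\le\eps/3$. For each other property, we show that the probability that it fails while the conclusion of Lemma~\ref{lem:omega} holds is $o(1)$.

For \textbf{C2}, consider the five ways in which a random pass from $x\in\Omega$ can fail to be good.
\begin{itemize}
\item Its part up to $T_2$ is not proper. This has probability at most $\theta$.
\item It has no colour after $T_2$. This has probability $o(1)$.
\item Some $z_a$ with $t_a>T_2$ is not usable. Let $f(y)$ be the probability of this for a pass that is at $y$ at time $T_2$. By~\eqref{eq:usable}, $f$ has average at most $k/\ell^2\le\beta$, and $f$ does not depend on the colours in $(T_1,T_2]$. Apply Lemma~\ref{lem:sup} to these colours. Whp this failure has probability at most $\theta$ from every position at time $T_1$.
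\item It ends outside $\Omega$. Let $f(y)$ be the probability of this for a pass that is at $y$ at time $T_3$. Then $f$ has average at most $\beta$ and does not depend on the colours in $(T_2,T_3]$. By Lemma~\ref{lem:sup}, whp this failure has probability at most $\theta$ from every position at time $T_2$.
\item For some $a$ with $t_a>T_2$, a wire in $Z(x_a)$ contains one of $x_0,\dots,x_{a-1}$. Given $x$, $S$ and the colours before $t_a$, the vertex $x_a$ is uniform, and only $\ell^{O(1)}$ of its values cause this. So the sum over $x$ of the probability of this failure has expectation $\ell^{O(1)}$. Whp the probability exceeds $\theta$ for only $\ell^{O(1)}$ vertices $x$.
\end{itemize}
A pass that fails in none of these ways is good, since $Z(x_a)$ includes the wire of $x_a$.

For \textbf{C3}, we seek an entry for the first vertex of each option among the colours in $(T_2,T_3]$. We then seek one for the second vertex, if there is one, among the colours in $(T_3,T_4]$. Only $\ell^{O(1)}$ zones intersect a given zone, so each colour fails independently with probability at most $2\beta$. As $(2\beta)^{T_1}\le n^{-2}$, a union bound gives \textbf{C3}.

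For \textbf{C4}, expose $\pi_k$ last. By~\eqref{eq:load}, the expectation of $\sum_{w,w'}\kappa(w,w')$ is at most $n(k\ell^8)^2$, and Markov's inequality applies.
\end{proof}

\subsection{A connecting lemma}

From now on, we fix an outcome as in Lemma~\ref{lem:late}. The only remaining randomness is in the choice of passes.

\begin{lemma}\label{lem:connect}
For every set $D$ of at most $2^{-m/2}n$ wires, there is $\Omega_D\subset\Omega$ with $|\Omega\setminus\Omega_D|\le\ell^{O(1)}(|D|+1)$ such that the following holds. Let $c\in\{2,4\}$, and let $v_1,\dots,v_c\in\Omega_D$ have pairwise disjoint zones. Then there are routes from $v_1,\dots,v_c$, each with at most $(\ell+1)k$ steps, such that
\begin{itemize}
\item they use disjoint sets of wires, and none of these wires is in $D$ or contains any $v_i$, and
\item for each $i\le c/2$, the routes from $v_{2i-1}$ and $v_{2i}$ have adjacent last vertices.
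\end{itemize}
\end{lemma}
\begin{proof}
We first remove the vertices from which $D$ is hard to avoid. We then choose the routes at random.

\paragraph{Cleaning.}
Let $B_0$ consist of the exceptional vertices in \textbf{C2} and those $x\in\Omega$ from which a random pass meets a wire of $D$ with probability more than $\theta$. By~\eqref{eq:load}, $|B_0|\le\ell^{O(1)}(|D|+1)=o(n)$. Start with $B=B_0$. While some $x\in\Omega\setminus B$ has $\sum_{y\in B}P(x,y)>\theta$, add it to $B$. If $|B|$ ever reaches $2|B_0|>0$, then \textbf{C1} gives
\[\theta|B|/2\le\sum_{x,y\in B}P(x,y)\le|B|^2/n+\theta^2|B|,\]
which is false. So the process stops with $|B|\le2|B_0|$, and we let $\Omega_D=\Omega\setminus B$.

Call a pass \emph{admissible} if it is good, meets no wire of $D$, and ends in $\Omega_D$. A random pass from any vertex of $\Omega_D$ is admissible with probability at least $1-7\theta\ge1/2$.

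\paragraph{Mixing.}
Independently for each $i$, start at $v_i$ and perform a sequence of $\ell$ passes. Each is a random pass from the end of the previous one, conditioned on being admissible. Let $w_i$ be the final vertex. The distribution $\mu_j$ of the position after $j$ passes satisfies $\mu_j\le2\mu_{j-1}P$ pointwise. By \textbf{C1},
\[\|\mu_j\|\le2n^{-1/2}+2\theta^2\|\mu_{j-1}\|,\qquad\text{and so}\qquad\|\mu_\ell\|\le3n^{-1/2}.\]
Call $w$ \emph{mixed} if $\sum_y|P(w,y)-1/n|\le\theta$. By \textbf{C1} and the Cauchy--Schwarz inequality, at most $\theta^2n$ vertices are not mixed. The bound on $\|\mu_\ell\|$ then shows that each $w_i$ is mixed with probability at least $1-3\theta$. In the same way, \textbf{C4} shows that whp $\kappa(w_{2i-1},w_{2i})\le\theta$.

\paragraph{Meeting.}
We end each sequence with one more random pass, which is not conditioned. Given all earlier passes, we couple the last passes from $w=w_{2i-1}$ and $w'=w_{2i}$, independently for different $i$.

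Suppose that $w,w'$ are mixed and $\kappa(w,w')\le\theta$; otherwise use any coupling. Let $N=2^{k-1-T_0}$, $\alpha_y=P(w,y)$ and $\alpha'_y=P(w',\pi_k(y))$. Give a pair $(S,S')$ with $\tau_S(w)=y$ and $\tau_{S'}(w')=\pi_k(y)$ the weight
\[\frac{1}{N^2\max\{\alpha_y,\alpha'_y,1/n\}},\]
and give all other pairs weight zero. The pairs with a given $S$ have total weight at most $1/N$, and the same holds for a given $S'$. So the weights can be increased to a coupling of two uniformly random sets. The original total weight is
\[\sum_y\frac{\alpha_y\alpha'_y}{\max\{\alpha_y,\alpha'_y,1/n\}}
\ge\sum_y\Big(\frac1n-\Big|\alpha_y-\frac1n\Big|-\Big|\alpha'_y-\frac1n\Big|\Big)\ge1-2\theta.\]
Each weight is at most $n/N^2$, so the pairs whose passes meet a common wire have total weight at most $\kappa(w,w')\le\theta$. With probability at least $1-3\theta$, the coupled passes therefore meet no common wire, and $\pi_k$ maps the end of one to the end of the other. Also, each is admissible with probability at least $1-7\theta$.

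\paragraph{Disjointness.}
It remains to exclude all other collisions between admissible passes. Consider one sequence, and condition on its passes before the $j$th. By~\eqref{eq:load} and~\eqref{eq:light}, we have two bounds.
\begin{itemize}
\item[(a)] Pass $j$ meets a given wire outside the zone of its starting vertex with probability at most $4\ell^{-4}$.
\item[(b)] Pass $j+1$ meets any given wire with probability at most $4n^{-1/20}k\ell^8\le\ell^{-4}$.
\end{itemize}
Each pass meets at most $k$ wires. We claim that any two passes, other than a coupled pair, are admissible and meet a common wire with probability $O(\ell^{-3})$.

For non-consecutive passes of one sequence, this follows from (b). For consecutive passes, the first is good, so the only wire it meets in the zone of its end is the wire containing that end. The second pass avoids this wire because it is proper, and (a) handles the other wires. Passes in different sequences are independent unless they are coupled, so (b) applies unless both are first passes. In that last case, every wire lies outside at least one of the two zones, and summing (a) over the wires gives the bound $8k\ell^{-4}$.

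There are $O(\ell^2)$ pairs of passes, so these collisions have total probability $o(1)$. Similarly, by (a), (b) and the properness of the first passes, an admissible pass meets a wire containing some $v_i$ with total probability $o(1)$.

Altogether, the probability of any failure is at most $4\cdot3\theta+2\cdot3\theta+4\cdot7\theta+o(1)<1$. If there is no failure, then concatenating each sequence gives the required routes.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For bounded $n$, the graph is complete with probability at least $1-n^2(1-1/n)^k$, which suffices once the constant is large. So we may assume that $n$ is large and $k=\ell+C$. By Lemmas~\ref{lem:reduce} and~\ref{lem:late}, it is enough to solve the tasks on disjoint sets of wires, assuming \textbf{C1}--\textbf{C4}.

Let $s=4+4(\ell+1)k$. For each task, consider the family of wire sets of those solutions that use at most $s$ wires. We verify the condition of Theorem~\ref{thm:haxell}. Let $I'$ be a nonempty set of tasks, and let $D$ be a set of at most $2s|I'|\le2^{-m/2}n$ wires. Take $\Omega_D$ from Lemma~\ref{lem:connect}.

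Call an option \emph{spoiled} if one of its entries lies outside $\Omega_D$ or on a wire of $D$. The options are disjoint, and each vertex is the entry of at most $k$ vertices. So at most $\ell^{O(1)}|I'|$ options are spoiled, and some task in $I'$ has only $\ell^{O(1)}$ spoiled options.

Recall that $R$ exceeds every fixed power of $\ell$. We can thus choose an unspoiled option from the first list of this task. Only $\ell^{O(1)}$ options have an entry whose zone intersects the zone of one of its entries. Hence we can choose an unspoiled option from the second list so that, using \textbf{C3}, all two or four entries have disjoint zones.

Apply Lemma~\ref{lem:connect} to these entries, pairing those of the first option with those of the second. In front of the route from each entry $x^*=\tau_t(x)$, put the step $x,\pi_t(x),x^*$. The wires containing the entries are distinct and are not used by the routes, and $x$ lies on no wire. So we obtain links, and they form a solution that uses at most $s$ wires and avoids $D$. Theorem~\ref{thm:haxell} now gives solutions of all tasks on disjoint sets of wires, and therefore $G$ is Hamiltonian.
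\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AEMM} S.~Akbari, O.~Etesami, H.~Mahini and M.~Mahmoody, On rainbow cycles in edge colored complete graphs, \emph{Australas. J. Combin.} 37 (2007), 33--42.
\bibitem{BPS} I.~Balla, A.~Pokrovskiy and B.~Sudakov, A remark on Hamilton cycles with few colors, \emph{Mosc. J. Comb. Number Theory} 7 (2017).
\bibitem{BDMP} B.~Bedert, N.~Dragani\'c, A.~M\"uyesser and M.~Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.
\bibitem{BMMP} C.~Bowtell, R.~Montgomery, A.~M\"uyesser and A.~Pokrovskiy, A proof of Andersen's rainbow path conjecture for large $n$, arXiv:2608.06369.
\bibitem{BJ} D.~Brada\v c and O.~Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
\bibitem{CM} D.~Christofides and K.~Markstr\"om, Random Latin square graphs, \emph{Random Structures Algorithms} 41 (2012).
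\bibitem{DKL} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e and B.~Sudakov, Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions, arXiv preprint, 2025.
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
\bibitem{ER} P.~Erd\H os and A.~R\'enyi, Probabilistic methods in group theory, \emph{J. Analyse Math.} 14 (1965), 127--138.
\bibitem{GMS} S.~Glock, D.~Munh\'a Correia and B.~Sudakov, Hamilton cycles in pseudorandom graphs, arXiv:2303.05356.
\bibitem{Hax} P.~E.~Haxell, A condition for matchability in hypergraphs, \emph{Graphs Combin.} 11 (1995), 245--248.
\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, \emph{Proc. Amer. Math. Soc.} (2025).
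\bibitem{KSz} J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs, \emph{Combin. Probab. Comput.} 3 (1994), 247--256.
\bibitem{KS} M.~Krivelevich and B.~Sudakov, Sparse pseudo-random graphs are Hamiltonian, \emph{J. Graph Theory} 42 (2003), 17--33.
\bibitem{MZ} J.~Ma and Z.~Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.
\bibitem{Muy} A.~M\"uyesser, Hamiltonicity of mildly pseudorandom regular graphs, arXiv:2609.35766.
\bibitem{PR} I.~Pak and R.~Radoi\v ci\'c, Hamiltonian paths in Cayley graphs, \emph{Discrete Math.} 309 (2009), 5501--5508.
\bibitem{Posa} L.~P\'osa, Hamiltonian circuits in random graphs, \emph{Discrete Math.} 14 (1976), 359--364.
\bibitem{RW} R.~W.~Robinson and N.~C.~Wormald, Almost all regular graphs are Hamiltonian, \emph{Random Structures Algorithms} 5 (1994), 363--374.
\end{thebibliography}

\end{document}
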